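\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\title[Stationary activity in Bak--Sneppen models]
{L\'evy flights and the scaling limit of the stationary activity in one-dimensional Bak--Sneppen models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the position of the smallest fitness in stationary Bak--Sneppen models in dimension one. For the one-sided rule we prove that this activity process has a scaling limit. There is an exponent $\sigma\in(1/2,1)$ such that, on a circle of $N$ sites and on the time scale $N^{1+\sigma}$, the rescaled position converges to a stationary process that does not depend on the interaction range. On the line, the limit has stationary increments and is self-similar of index $1/(1+\sigma)$. The jump tail is asymptotic to $Cx^{-2\sigma}$ in both directions, and the lifetime of a species has a tail of order $n^{-\sigma/(1+\sigma)}$.

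For every finite window, including the original nearest-neighbour rule, we prove the corresponding scaling relations up to constant factors. In particular, the jump and lifetime tails lie between two powers, and the rescaled activity has non-degenerate subsequential limits. Uniqueness of the limit for the original rule remains open.
\end{abstract}

\maketitle

\section{Introduction and main results}

Fix integers $l,r\geq0$ with $l+r\geq1$, and give each site of $\Z/N\Z$ a fitness. At step $n$, locate the site $Y^N_n$ of smallest fitness and give the sites $Y^N_n-l,\ldots,Y^N_n+r$ fresh independent $\operatorname{Exp}(1)$ values. The choice $l=r=1$ is the model of Bak and Sneppen \cite{BS}, and we call the model \emph{one-sided} when $l=0$. The chain is always taken in its stationary regime, with $n\in\Z$, and $Y^N$ is its \emph{activity process}.

The evidence for self-organized criticality in \cite{BS} is largely dynamical. With no parameter tuned, the distance between successive mutations appears to follow a power law, and a given site alternates between bursts and long periods of stasis. This paper proves such statements and, for the one-sided rule, constructs the continuum process behind them.

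The natural scales come from avalanches on $\Z$. A $t$-avalanche begins with an update at the origin, all other fitnesses being above $t$, and ends when no fitness is below $t$. Let $S_t$ be the number of sites it refreshes and $T_t$ its number of updates. Set
\[
 m(t)=\E[S_t],\qquad d(t)=\E[T_t],\qquad
 \xi(t)=\frac{\E[S_t^2]}{m(t)},\qquad \Theta(t)=\frac{d(t)\xi(t)}{m(t)}
\]
for $t<t_c:=\sup\{t:m(t)<\infty\}$. We shall see that $\xi$ and $\Theta$ are the width and the duration of a typical large avalanche. For $x,n\geq1$ put
\[
 t_x=\inf\{t\geq0:\xi(t)\geq x\},\quad d_x=d(t_x),\quad \Theta_x=\Theta(t_x),\quad
 x_n=\inf\{x\geq1:\Theta_x\geq n\}.
\]
As $N\to\infty$, the process $(Y^N_n-Y^N_0)_n$ converges locally to a process $Y$ on $\Z$ with stationary increments (Proposition~\ref{prop:local}). Pick one of the sites refreshed by $Y$ at step $0$ uniformly, and let $\Lambda\geq1$ be the next step at which it is refreshed. Thus $\Lambda$ is the lifetime of a newborn species. Convergence of processes refers to finite-dimensional distributions, and $\T=\R/\Z$.

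\begin{theorem}[Scaling limit of the one-sided dynamics]\label{thm:main}
Let $l=0$. There is $\sigma\in(1/2,1)$, independent of $r$, such that $\Theta_x\sim c_rx^D$ with $D=1+\sigma$ and $c_r>0$, and the following hold.
\begin{enumerate}
\item[\rm(i)] As $N\to\infty$, the process $(Y^N_{\lfloor u\Theta_N\rfloor}/N)_{u\in\R}$ converges to a stationary, stochastically continuous process $Z^\circ$ on $\T$.
\item[\rm(ii)] As $x\to\infty$, the process $(Y_{\lfloor u\Theta_x\rfloor}/x)_{u\in\R}$ converges to a real process $Z$ with stationary increments. It is self-similar of index $1/D$, and $Z_1\neq0$ almost surely. The laws of $Z^\circ$ and $Z$ do not depend on $r$.
\item[\rm(iii)] There is $C_r\in(0,\infty)$ such that
\[
 \PP(Y_1>x)\sim\PP(Y_1<-x)\sim C_rx^{-2\sigma},\qquad x\to\infty.
\]
\item[\rm(iv)] One has $\PP(\Lambda>n)\asymp n^{1/D-1}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Scaling relations for every window]\label{thm:general}
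For all $l,r$ there are $a,c,C>0$ such that, for $1\leq x\leq y$,
\begin{equation}\label{eq:regular}
 c\Big(\frac yx\Big)^a\leq\frac{d_y}{d_x}\leq C\Big(\frac yx\Big)^{1/a},\qquad
 c\Big(\frac yx\Big)^{1+a}\leq\frac{\Theta_y}{\Theta_x}\leq C\Big(\frac yx\Big)^{1/a},
\end{equation}
and the following hold for all $x,n,\kappa\geq1$.
\begin{enumerate}
\item[\rm(i)] $\PP(|Y_1|>x)\asymp1/d_x$.
\item[\rm(ii)] $\PP(|Y_n|>\kappa x_n)\leq C\kappa^{-a}$, and $\PP(|Y_n|\leq x_n/\kappa)\leq C\kappa^{-a}$ if $\kappa\leq x_n$.
\item[\rm(iii)] $\PP(\Lambda>n)\asymp x_n/n$.
\end{enumerate}
In particular, the jump and lifetime tails lie between two negative powers. Every sequence $x\to\infty$ has a subsequence along which $(Y_{\lfloor u\Theta_x\rfloor}/x)_u$ converges, and the limit is almost surely nonzero at each $u\neq0$.
\end{theorem}

The exponent $\sigma$ is determined by a fixed point of a min-plus recursion (Lemma~\ref{lem:profile}), and $Z^\circ$ is a limit of explicit chains on Poisson configurations (Proposition~\ref{prop:limit}). The bound in \cite[Proposition~4.9]{H1} reads $\xi\leq Cm^{3/2}$ in our notation, and gives $\sigma\geq2/3$. The mean number of jumps larger than $x$ in $\Theta_x$ steps is of order $x^{1-\sigma}$ and diverges, which is why we do not use a Skorokhod topology. When $l,r\geq1$, we prove neither the existence of exponents nor the uniqueness of the limit.

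\smallskip\noindent
\emph{Predictions and earlier work.}
Paczuski, Maslov and Bak \cite{PMB} derived from a scaling ansatz the exponents $\pi$ and $\tau_{\rm first}$ of the mass functions of jumps and return times. Theorem~\ref{thm:general} is a form of their relations that does not presuppose exponents. In terms of tails, Theorem~\ref{thm:main} gives $\pi=2D-1$ and $\tau_{\rm first}=2-1/D$. For the one-sided model, Maslov, De Los Rios, Marsili and Zhang \cite{MDMZ} found the closed equation for the range and predicted $D=1.701(3)$ and $\pi=2.401(6)$. Head and Rodgers \cite{HR} measured $\pi=2.42(5)$, with the same exponent in both directions. Part (iii) shows that even the two amplitudes agree. Exact space-time results were known for a variant with infinitely many traits per site \cite{BP}, whose avalanches are branching processes.

On the rigorous side, the avalanche hierarchy of \cite{Maslov} was constructed by Meester and Znamenski \cite{MZ1,MZ2}. H\'enard proved sharpness and polynomial lower bounds on the critical range for the one-sided model \cite{H1}. He also identified the limit of the stationary fitnesses on $\Z^d$ \cite{H2}. These results concern a single avalanche or a single time. We know of no earlier scaling limit for the stationary dynamics, and of no earlier proof of power bounds for its jumps.

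\smallskip\noindent
\emph{One scale, and an exact formula for increments.}
For any window, the odds that the size-biased range exceeds a given length grow exponentially in $\tau=\log d(t)$. This forces ranges and durations to live on the single scales $\xi$ and $\Theta$. Two instants of the stationary process first belong to a common avalanche at some level, and integrating over this level gives an exact formula for the law of $Y_n$. Theorem~\ref{thm:general} follows from these two facts.

\smallskip\noindent
\emph{From the range law to the dynamics.}
For $l=0$, the normalized tail of the range follows, up to a summable error, a flow that replaces two independent samples by their sum or their minimum. The maximum identity \cite[Lemma~4.3]{H1} is essentially the first moment of this statement. The flow is a continuous-time relative of the distance in the random series-parallel graph \cite{HJ,AC}, whose growth rate is studied in \cite{CDDS,DHLZ}. We prove that it converges to a self-similar profile.

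Observed only between $t$-avalanches, the dynamics is again a Bak--Sneppen chain, whose windows are the avalanche ranges. Almost all these windows are microscopic, and the main difficulty is to remove them. We show that discarding those shorter than $\varepsilon\xi$ changes the order of the others with probability $O(\varepsilon^{2\sigma-1})$. Since $\sigma>1/2$, this leaves a chain with a continuum limit.

Section~\ref{sec:hierarchy} recalls the hierarchy, and Section~\ref{sec:subcritical} establishes the subcritical estimates. Section~\ref{sec:relations} proves Theorem~\ref{thm:general}. Section~\ref{sec:profile} treats the one-sided range law, and Section~\ref{sec:limit} proves Theorem~\ref{thm:main}. The constants $a,c,C>0$ may depend on $(l,r)$ and change from line to line.

\subsection*{Disclosure on the use of AI}
This manuscript was written by an AI system.

\section{The avalanche hierarchy and the stationary process}\label{sec:hierarchy}

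A $t$-avalanche selects sites $y_0=0,y_1,\ldots,y_{T-1}$ and refreshes an interval $I=[-L,R]$. We write $X=L+R=S-1\geq1$, and omit the level when it is clear. A prime on $I,S,X,T$ or $y_k$ denotes an independent copy at the same level.

We use the following description, on $\Z$ and on $\Z/N\Z$; see \cite[Section~4]{MZ2}, \cite[Lemma~2.2]{H1} and \cite[Proposition~2.1]{H2}. Its proof uses only the lack of memory of the exponential law, and is the same for every window.

\begin{lemma}[Hierarchy]\label{lem:hierarchy}
Given the sites selected by a finite $t$-avalanche, the final fitnesses on its range are independent with law $t+\operatorname{Exp}(1)$. The avalanches at different levels can be coupled as follows. Each site $u$ of the current range rings at rate one in the level. When it rings at level $t$, an independent $t$-avalanche translated by $u$ is appended:
\[
 I\mapsto I\cup(u+I'),\qquad T\mapsto T+T',\qquad y_{T+k}=u+y'_k.
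\]
\end{lemma}

We call the old avalanche the \emph{host} and the appended one the \emph{graft}. Derivatives of expectations in $t$ are computed by compensation. When a moment is not yet known to be finite below $t_c$, the linear differential inequality that we obtain also holds for the truncated variables, and Gronwall's lemma gives finiteness. The first example is the range--duration identity $d'=md$ of \cite{Maslov,MZ2}. We often use
\[
 \tau=\log d(t),\qquad \partial_\tau=m^{-1}\partial_t,
\]
as the level parameter.

An avalanche on the circle is the projection of an avalanche on $\Z$ as long as the latter has at most $N$ sites. Its range therefore has $S\wedge N$ sites, and its mean duration $d^{(N)}$ satisfies
\begin{equation}\label{eq:circle}
 \E[T;S\leq N]\leq d^{(N)}(t)=\exp\int_0^t\E[S_s\wedge N]\,ds\leq d(t).
\end{equation}

Call $n$ a \emph{$t$-cut} if all fitnesses exceed $t$ just before step $n$. The pieces of the trajectory between consecutive cuts are, after recentring, independent $t$-avalanches on the circle. Each is independent of the configuration at its start. An avalanche covering the circle erases the past, so the stationary law is unique. Under it, the cuts form a stationary renewal process. In particular, the avalanche containing time $0$ is biased by its duration, and time $0$ is uniform within it.

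\section{Subcritical ranges and durations}\label{sec:subcritical}

In this section $l$ and $r$ are arbitrary. Put
\[
 \mu=\E[X]=m-1,\qquad M(y)=\E[X\wedge y],\qquad \overline M(y)=\mu-M(y).
\]

\begin{lemma}[Growth of the odds]\label{lem:odds}
One has $\mu^2/8\leq\mu'\leq m^2/2$ on $[0,t_c)$. The level $t_c$ is finite, and $m,d\to\infty$ as $t\uparrow t_c$. If $t>0$ and $\mu(t)\geq128$, then for every integer $n\geq1$,
\begin{equation}\label{eq:odds}
 \partial_\tau\log\frac{\overline M(n)}{M(n)}\geq\frac1{64}.
\end{equation}
\end{lemma}

\begin{proof}
Let $g(k)=\E[S\wedge k]=1+M(k-1)\geq M(k)$ and $G(j)=\sum_{k=1}^jg(k)$. Summed over its root, a graft with right extent $j$ moves the right end of the host by $\sum_{k\leq j}(S\wedge k)$. The same holds on the left, so
\begin{equation}\label{eq:mu}
 \mu'=\E[G(L)+G(R)].
\end{equation}

Let $h(v)=\PP(v+I\not\subset[1,n])$ for $1\leq v\leq n$. The exit event is $\{v\leq L\}\cup\{v>n-R\}$, so $\sum_vh(v)=M(n)$. Moreover,
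\[
 h'(v)=\sum_{u=1}^n\PP(u\in v+I\subset[1,n])\,h(u).
\]
There are $(n-X)_+$ translates of $I$ inside $[1,n]$, and $(u-1-X)_++(n-u-X)_+$ of them avoid $u$. Hence
\[
 \partial_tM(n)=\sum_{u=1}^nh(u)\Delta(u),\qquad \Delta(u)=1+M(u-1)+M(n-u)-M(n).
\]
Concavity of $M$ gives
\begin{equation}\label{eq:M1}
 \partial_t\log M(n)\leq1+2M(n/2)-M(n).
\end{equation}

Next, obtain $(L^*,R^*)$ from $(L,R)$ by lowering the larger coordinate by one, repeatedly, until the sum is $X\wedge n$. This does not change the set of exit positions. Since $\Delta(u)\leq g(u)\wedge g(n+1-u)$ and $G$ is superadditive,
\begin{equation}\label{eq:M2}
 \partial_tM(n)\leq\E[G(L^*)+G(R^*)]\leq\E[G(X\wedge n)]\leq M(n)+\tfrac12M(n)^2.
\end{equation}
The last step uses $\PP(X\geq k)=M(k)-M(k-1)$. The passage to $(L^*,R^*)$ removes $(X-n)_+$ terms $g(k)$, each with $k>n/2$. Comparing with \eqref{eq:mu},
\begin{equation}\label{eq:M3}
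 \partial_t\overline M(n)\geq\overline M(n)M(n/2).
\end{equation}

Superadditivity also gives $\mu'\leq\E[G(X)]\leq\mu+\mu^2/2\leq m^2/2$. On the other hand, $4g(k)\geq M(2k-1)+M(2k)$ and $L\vee R\geq\lceil X/2\rceil$, so
\[
 \mu'\geq\frac14\sum_{j\geq1}\PP(X\geq j)M(j)\geq\frac{\mu^2}8.
\]
Thus $t_c<\infty$. If $\mu$ stayed bounded, \eqref{eq:M2} would bound $M(n)$ uniformly in $n$ beyond $t_c$. Hence $m\to\infty$. Then $m'\leq m^2/2$ gives $m\geq2/(t_c-t)$, and $d\to\infty$.

Finally, \eqref{eq:M1}, \eqref{eq:M2} and \eqref{eq:M3} yield
\[
 \partial_t\log\frac{\overline M(n)}{M(n)}
 \geq\max\Big\{M(n)-M(n/2),\,M(n/2)-\frac{M(n)}2\Big\}-1\geq\frac{M(n)}4-1.
\]
If $M(n)\leq\mu/8$, we use instead
\[
 \partial_t\log\frac{\overline M(n)}{M(n)}=\frac{\mu}{\overline M(n)}\,\partial_t\log\frac{\mu}{M(n)}\geq\frac\mu{16}-1.
\]
In both cases the derivative is at least $\mu/32-1\geq m/64$.
\end{proof}

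\begin{proposition}[A single length scale]\label{prop:length}
For $0\leq s\leq t<t_c$, $k\geq2$ and $y\geq1$,
\begin{gather}
 c\Big(\frac{d(t)}{d(s)}\Big)^a\leq\frac{\xi(t)}{\xi(s)}\leq C\Big(\frac{d(t)}{d(s)}\Big)^{1/a},\label{eq:xi}\\
 \E[S^k]\leq C_km\xi^{k-1},\qquad \E[S\wedge y]\leq Cm(y/\xi)^a.\label{eq:Smom}
\end{gather}
\end{proposition}

\begin{proof}
We parametrize by $\tau$. It suffices to work beyond a fixed $\tau_0$ from which \eqref{eq:odds} applies. Let $\zeta=\min\{n:M(n)\geq\mu/2\}$. If $n<\zeta(\tau_1)$ and $\tau\geq\tau_1\geq\tau_0$, then \eqref{eq:odds} gives
\begin{equation}\label{eq:lowtail}
 M(n)\leq\mu\,e^{-(\tau-\tau_1)/64}\quad\text{at level }\tau,
\end{equation}
and $n<\zeta(\tau)$. Take $n=\zeta(\tau_1)-1$. Concavity gives $\mu/2\leq M(\zeta)\leq\zeta M(n)/n$, and therefore
\begin{equation}\label{eq:zeta}
 \zeta(\tau)\geq\tfrac14\,\zeta(\tau_1)\,e^{(\tau-\tau_1)/64}.
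\end{equation}

Put $\mu_k=\E[X^k]$ and $z_k=(\mu_k/\mu)^{1/(k-1)}$, which increases with $k$. A graft enlarges the host for at most $S\wedge X'$ roots, and by at most $X'$ sites. Thus
\[
 \mu_k'\leq\E\big[(S\wedge X')\big((X+X')^k-X^k\big)\big]\leq m\mu_k+C_k\mu_2\mu_{k-1}.
\]
All moments are therefore finite, by induction. Log-convexity gives $\mu_{k-1}\leq\mu_k/z_k$, and hence
\begin{equation}\label{eq:zk}
 \partial_\tau\log z_k\leq\frac{1+C_kz_2/z_k}{k-1}.
\end{equation}

Fix $k\geq129$, and call a level \emph{balanced} if $z_2\geq z_k/C_k$. The right side of \eqref{eq:zk} is always bounded, and it is at most $1/64$ at unbalanced levels. At a balanced level $\tau_1$, apply the Paley--Zygmund inequality to the size-biased version of $X$, whose mean is $z_2$ and whose second moment is $z_3^2\leq z_k^2$. It gives $\overline M(\lfloor z_2/4\rfloor)\geq c_k\mu$. By \eqref{eq:odds}, there is then a constant $b=b_k$ such that $\zeta(\tau_1+b)\geq c_kz_k(\tau_1)$.

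Given $\tau\geq\tau_0+b$, let $\tau_1$ be the last balanced level in $[\tau_0,\tau-b]$, or $\tau_0$ if there is none. By \eqref{eq:zk} and \eqref{eq:zeta},
\[
 z_k(\tau)\leq C_kz_k(\tau_1)e^{(\tau-\tau_1)/64}\leq C_k\zeta(\tau).
\]
Conversely, $\overline M(n)\leq\mu_2/n$ gives $\zeta\leq2z_2+1$. Thus $\zeta$, $\xi$ and each $z_k$ are comparable. The moment bound follows, and \eqref{eq:xi} follows from \eqref{eq:zeta} and \eqref{eq:zk}. For the last bound, apply \eqref{eq:lowtail} at the first level $\tau_1\geq\tau_0$ where $\xi\geq Cy$, and use \eqref{eq:xi}.
\end{proof}

Since $0\leq\partial_\tau\log m\leq1/2$, the ratio $\Theta/\xi=d/m$ satisfies
\begin{equation}\label{eq:dm}
 \tfrac12\leq\partial_\tau\log(d/m)\leq1.
\end{equation}
Together with \eqref{eq:xi}, this proves \eqref{eq:regular} and $\Theta_{x_n}\asymp n$.

\begin{proposition}[A single time scale]\label{prop:time}
For $t<t_c$ and integers $n,y\geq1$,
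\begin{gather}
 \E[ST]\leq Cd\xi,\qquad \E[T^2]\leq Cd\Theta,\label{eq:Tmom}\\
 \E[T\wedge n]\leq Cd\,(n/\Theta)^a,\qquad \E[T;S\leq y]\leq Cd\,(y/\xi)^a.\label{eq:Tlow}
\end{gather}
On the circle, the second moment of the duration is at most $Cd^{(N)}Nd/m$.
\end{proposition}

\begin{proof}
Summed over its root, a graft adds at most $X'(S\wedge X')$ sites. Hence
\[
 \partial_t\E[XT]\leq d\,\E[SX]+d\mu_2+m\E[XT],\qquad
 \partial_t\E[T^2]=2d\,\E[ST]+m\E[T^2].
\]
The first relation gives $\partial_\tau(\E[XT]/d)\leq C\xi$, and the second then gives $\partial_\tau(\E[T^2]/d)\leq C\Theta$. Since $\xi$ and $\Theta$ grow exponentially in $\tau$, integration proves \eqref{eq:Tmom}. On the circle, use $\E[ST]\leq Nd$ in the second relation, together with \eqref{eq:dm}.

Next, let $s<t$ satisfy $\tau(t)-\tau(s)=1$. On $[s,t]$ the functions $m,d,\xi,\Theta$ vary by bounded factors, and $t-s\asymp1/m$. By \eqref{eq:Smom}, $\E[S_s;S_s\geq c\xi]\geq m(s)/2$ for small $c$. On this event, choose $\lceil c\xi\rceil$ sites of $I_s$. The total duration of the grafts rooted there during $(s,t]$ is compound Poisson, with mean of order $\xi d/m=\Theta$ and variance at most $C\Theta^2$. Paley--Zygmund gives $\E[S_t;T_t\geq c\Theta]\geq cm$. Now
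\[
 \partial_t\E[T\wedge n]\leq\E[S;T<n]\,\E[T\wedge n],
\]
so $\partial_\tau\log(\E[T\wedge n]/d)\leq-c$ as soon as $\Theta\geq Cn$. This proves the first bound in \eqref{eq:Tlow}.

For the second, \eqref{eq:circle} gives $\E[T;S\leq y]\leq d\exp\{-\int_0^t\E[(S_s-y)_+]\,ds\}$. By \eqref{eq:Smom}, the integrand is at least $m(s)/2$ once $\xi(s)\geq Cy$. We conclude by \eqref{eq:xi}.
\end{proof}

\section{Jumps, displacements and lifetimes}\label{sec:relations}

A \emph{marked $t$-avalanche} is an avalanche on $\Z$ biased by $T$, together with a uniform index $k\in\{0,\ldots,T-1\}$. Its increments are the variables $y_{k+j}-y_k$. By \eqref{eq:Tmom},
\begin{equation}\label{eq:marked}
 \PP_{\rm marked}(S>y)\leq C\xi/y,\qquad \PP_{\rm marked}(T>n)\leq C\Theta/n.
\end{equation}

\begin{proposition}[Infinite-volume limit]\label{prop:local}
Let $t<t_c$. The process $Y^N$ can be coupled with a marked $t$-avalanche so that, with probability at least
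\begin{equation}\label{eq:error}
 1-C(n/\Theta(t))^a-C\xi(t)/N,
\end{equation}
the increments of the avalanche are defined for $|j|\leq n$ and equal $Y^N_j-Y^N_0$ modulo $N$. Consequently $(Y^N_j-Y^N_0)_{|j|\leq n}$, with values taken in $(-N/2,N/2]$, converges in total variation. The limit $Y$ admits the same coupling with $N=\infty$.
\end{proposition}

\begin{proof}
The avalanche of $Y^N$ containing time $0$ is the marked avalanche of the circle. On $\{S\leq N\}$ the two unmarked laws coincide, and the normalizing factors satisfy $1/d^{(N)}\geq1/d$. The marked laws thus have a common part of mass $\E[T;S\leq N]/d\geq1-C\xi/N$. The mark is within $n$ steps of an end with probability at most $2\E[T\wedge n]/d$, which is controlled by \eqref{eq:Tlow}. For the convergence, let $N\to\infty$ and then $t\uparrow t_c$.
\end{proof}

\begin{proposition}[Law of an increment]\label{prop:formula}
For $n\geq1$ and $E\subset\Z$,
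\begin{equation}\label{eq:formula}
 \PP(Y_n\in E)=\int_0^{t_c}\E\Big[\sum_{u\in I_s}\ \sum_{\substack{0\leq k<T_s,\ 0\leq k'<T'_s\\ T_s-k+k'=n}}\one\{u+y'_{k'}-y_k\in E\}\Big]\frac{ds}{d(s)}.
\end{equation}
The integral over $[0,t]$ is at most $C\Theta(t)/n$.
\end{proposition}

\begin{proof}
Let $H(t)$ be the mean number of indices $k$ with $k+n<T_t$ and $y_{k+n}-y_k\in E$. A graft creates pairs of indices inside itself, and pairs with one index in the host. Thus $H'-mH$ is the expectation in \eqref{eq:formula}, and $H(0)=0$. The integral over $[0,t]$ is therefore $H(t)/d(t)$. It is at most $C\Theta(t)/n$ by \eqref{eq:marked}, and it tends to $\PP(Y_n\in E)$ by Proposition~\ref{prop:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
\emph{Jumps.} For $n=1$, writing $y^*=y_{T-1}$ for the last selected site,
\begin{equation}\label{eq:jump}
 \PP(Y_1\in E)=\int_0^{t_c}\E\big[\#\{u\in I_s:u-y^*\in E\}\big]\frac{ds}{d(s)}.
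\end{equation}
For $E=\{z:|z|>x\}$, the cardinality lies between $(S-2x-1)_+$ and $S\one_{\{S>x\}}$. Note that $\int_t^{t_c}m/d=1/d(t)$. By \eqref{eq:Smom}, the lower bound has mean at least $m/2$ for $s\geq t_{Cx}$. This gives $\PP(|Y_1|>x)\geq c/d_x$.

The levels $s\geq t_x$ contribute at most $1/d_x$. For $s<t_x$, \eqref{eq:xi} and \eqref{eq:Smom} with $k$ large give $\E[S;S>x]\leq Cm\,(d(s)/d_x)^2$. These levels contribute at most $C/d_x$, which proves (i).

\smallskip\noindent
\emph{Displacements.} Apply Proposition~\ref{prop:local} and \eqref{eq:marked} at $t=t_{\sqrt\kappa x_n}$. They give
\[
 \PP(|Y_n|>\kappa x_n)\leq C(n/\Theta(t))^a+C\kappa^{-1/2}\leq C\kappa^{-a}.
\]
For the other bound, put $y=x_n/\kappa\geq1$, and split \eqref{eq:formula} with $E=[-y,y]$ at $t=t_{x_n/\sqrt\kappa}$. There are at most $T'$ pairs $(k,k')$, and each leaves at most $S\wedge(2y+1)$ choices of $u$. Therefore
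\[
 \PP(|Y_n|\leq y)\leq C\frac{\Theta(t)}n+\int_t^{t_c}\E[S_s\wedge(2y+1)]\,ds
 \leq C\frac{\Theta(t)}n+C\Big(\frac y{\xi(t)}\Big)^a\leq C\kappa^{-a}.
\]
This proves (ii). By (ii), \eqref{eq:regular} and stationarity of the increments, the rescaled processes are tight at each time and asymptotically equicontinuous in probability. A diagonal argument over rational times gives the subsequential limits.

\smallskip\noindent
\emph{Lifetimes.} Let $V_n$ be the mean number of distinct sites refreshed by $Y$ in $n$ consecutive steps. By stationarity,
\begin{equation}\label{eq:V}
 V_{n+1}-V_n=(l+r+1)\,\PP(\Lambda>n).
\end{equation}
On the circle, cut the steps $0,\ldots,n-1$ into $t$-avalanches. Those starting after time $0$ have mean total range at most $nm/d^{(N)}$. Adding the one containing time $0$ and letting $N\to\infty$, we get $V_n\leq(\E[ST]+nm)/d$. At $t=t_{x_n}$ this reads $V_n\leq Cx_n$.

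By \eqref{eq:Tlow} and \eqref{eq:marked}, a marked $t_x$-avalanche has $S\geq cx$ and $T\leq C\Theta_x$ with probability at least $1/2$. Hence $V_{\lceil3C\Theta_x\rceil}\geq cx/2$. By \eqref{eq:regular}, there is a constant integer $b$ with $V_{bn}-V_n\geq x_n$. The increments \eqref{eq:V} are non-increasing, so they lie between $x_n/(bn)$ and $V_n/n$. This proves (iii).
\end{proof}

\section{The one-sided range law near criticality}\label{sec:profile}

From now on $l=0$.

\begin{proposition}[Limit profile]\label{prop:profile}
There are $\beta\in(1/2,1)$ and a continuous, positive, non-increasing probability density $\varphi$ on $(0,\infty)$, both independent of $r$, such that as $t\uparrow t_c$,
\begin{equation}\label{eq:profile}
 m\sim c_1d^{1/2},\qquad \xi\sim c_2d^\beta,\qquad
 \frac\xi m\,\PP(X>y\xi)\longrightarrow\varphi(y)\quad(y>0),
\end{equation}
with $c_1,c_2>0$. Put $\sigma=1/(2\beta)$ and $F(y)=\int_0^y\varphi$. Then $F(y)\leq Cy^\sigma$, and $\E[S\wedge y\xi]/m\to F(y)$.
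\end{proposition}

In particular, $m$, $d$ and $\Theta$ are asymptotic to constant multiples of $\xi^\sigma$, $\xi^{2\sigma}$ and $\xi^{1+\sigma}$.

Let $q_k=\PP(X\geq k)$ for $k\geq0$. A graft rooted at $u\leq X<k$ reaches $k$ with probability $q_{k-u}$. This gives the triangular system of \cite{MDMZ,H1}:
\[
 q_k'=\sum_{u=0}^kq_uq_{k-u}-q_k\sum_{u=0}^kq_u.
\]
Let $K$ have law $p_k=q_k/m$, so that $\E[K]=(\xi-1)/2$, and put $\chi=\sum_kp_k^2\leq1/m$. Summing the system gives $\partial_\tau\log m=(1-\chi)/2$. Since $\int\chi\,d\tau\leq t_c$, we obtain $m\sim c_1d^{1/2}$.

We use the same letter for a nonnegative random variable and its law. If $A'$ is an independent copy of $A$, set
\[
 \mathcal V(A)=\operatorname{Law}(A+A')+\tfrac12\operatorname{Law}(A\wedge A')-\tfrac32\operatorname{Law}(A).
\]
Since $\PP(K\wedge K'=k)=p_k(2-2\PP(K\leq k)+p_k)$, the system becomes
\begin{equation}\label{eq:perturbed}
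 \partial_\tau p=\mathcal V(p)+e,\qquad e_k=\tfrac12p_k(\chi-p_k),\qquad |e_k|\leq p_k/m.
\end{equation}

Let $\Phi_\tau$ be the flow of $\partial_\tau A=\mathcal V(A)$, which is well posed in total variation. It has the following Wild representation \cite{Wild}. Run a binary Yule tree of rate $3/2$ for time $\tau$. Label each branch point independently by $+$ with probability $2/3$, and by $\wedge$ otherwise. Put independent copies $A_i$ of $A$ on the leaves. Then $\Phi_\tau A$ is the law of the value $f((A_i)_i)$ at the root.

The function $f$ is the minimum of the sums $\sum_{i\in\Gamma}A_i$ over a family of sets $\Gamma$ of leaves. It is thus concave, non-decreasing and homogeneous. It is also $1$-Lipschitz in $\ell^1$, so the flow is jointly continuous for the Wasserstein distance $W_1$.

For $A\not\equiv0$ with finite mean, write $M_A(x)=\E[A\wedge x]$ for $0<x\leq\infty$, and
\[
 \dist(A,\tilde A)=\sup_x\big|\log M_A(x)-\log M_{\tilde A}(x)\big|.
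\]
This is finite, because $M_A(x)/x\to\PP(A>0)$ as $x\to0$. Recall that a continuous, concave, non-decreasing function vanishing at $0$ is a positive mixture of the functions $y\mapsto y\wedge x$.

\begin{lemma}[Uniform stability]\label{lem:stable}
For all $\tau\geq0$, $\dist(\Phi_\tau A,\Phi_\tau\tilde A)\leq3\dist(A,\tilde A)$.
\end{lemma}

\begin{proof}
Replacing the leaves one at a time shows that $\Phi_\tau$ preserves the order $M_A\geq M_{\tilde A}$. Also,
\begin{equation}\label{eq:Mgrowth}
 -\tfrac32\leq\partial_\tau\log M_{\Phi_\tau A}(x)\leq1.
\end{equation}
An atom at zero only delays the flow. Indeed, expanding $\mathcal V$ gives
\[
 \mathcal V\big((1-\theta)\delta_0+\theta A\big)=\tfrac12\theta(1-\theta)(A-\delta_0)+\theta^2\mathcal V(A).
\]
Let $\theta_\tau$ solve $\partial_\tau\theta_\tau=\theta_\tau(1-\theta_\tau)/2$ with $\theta_0=\theta\in(0,1]$. Then
\begin{equation}\label{eq:dust}
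 \Phi_\tau\big((1-\theta)\delta_0+\theta A\big)=(1-\theta_\tau)\delta_0+\theta_\tau\Phi_{\tau-b}A,\qquad
 b=\int_0^\tau(1-\theta_s)\,ds\leq2\log\frac1\theta.
\end{equation}
If $M_{\tilde A}\geq\theta M_A$, then $\tilde A$ dominates $(1-\theta)\delta_0+\theta A$ in the above order. By \eqref{eq:dust} and \eqref{eq:Mgrowth}, $M_{\Phi_\tau\tilde A}\geq\theta e^{-b}M_{\Phi_\tau A}\geq\theta^3M_{\Phi_\tau A}$.
\end{proof}

\begin{lemma}[A self-similar solution]\label{lem:profile}
There is a variable $B$ with mean $1/2$ such that $\Phi_\tau B=e^{\beta\tau}B$ in law, where
\[
 \beta=\tfrac12+\E[B\wedge B']\in(\tfrac12,1).
\]
It has a continuous positive density $\varphi$ on $(0,\infty)$, and its distribution function satisfies $F(y)\leq Cy^{1/(2\beta)}$.
\end{lemma}

\begin{proof}
Along the flow, using $(A\wedge A')^2\leq AA'$,
\[
 \partial_\tau\E[A]=\tfrac12\E[A]+\tfrac12\E[A\wedge A'],\qquad
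 \partial_\tau\E[A^2]\leq\tfrac12\E[A^2]+\tfrac52\E[A]^2.
\]
Thus $v=\E[A^2]/\E[A]^2$ satisfies
\begin{equation}\label{eq:v}
 \partial_\tau v\leq(5-v)/2.
\end{equation}
The flow, rescaled to keep the mean equal to $1/2$, therefore preserves the convex $W_1$-compact set of laws with this mean and $v\leq5$. Apply Schauder's theorem at the times $2^{-j}$ and pass to a limit point. This gives a fixed point $B$ of the rescaled flow. Its dilation factor is multiplicative, so it equals $e^{\beta\tau}$, and the equation for the mean identifies $\beta$.

By \eqref{eq:dust}, an atom of $B$ at zero would decay, so there is none. Since $F(ye^{-\beta\tau})$ is differentiable in $\tau$, the function $F$ is differentiable on $(0,\infty)$, and
\begin{equation}\label{eq:F}
 \beta yF'(y)=\tfrac12F(y)+\tfrac12F(y)^2-\PP(B+B'\leq y)\geq\tfrac12F(y)(1-F(y)).
\end{equation}
In particular, $\varphi=F'$ is continuous. The event that the tree has one leaf gives $F(ye^{-\beta\tau})\geq e^{-3\tau/2}F(y)$, so $F>0$ on $(0,\infty)$. If $F(y)=1$, then \eqref{eq:F} forces $F(y/2)=1$, and iterating gives $B=0$. Hence $0<F<1$ and $\varphi>0$. Integrating the inequality in \eqref{eq:F} gives the bound on $F$.
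\end{proof}

\begin{lemma}[Convergence of the flow]\label{lem:convergence}
If $A\not\equiv0$ has a finite second moment, then $e^{-\beta\tau}\Phi_\tau A$ converges in $W_1$ to a positive multiple of $B$.
\end{lemma}

\begin{proof}
We build a Lyapunov functional from a left eigenvector, as in Perron--Frobenius theory.

\smallskip\noindent
\emph{Step 1: the eigenvector.}
Take the tree at time $1$, with independent copies $B_i$ on its leaves. Let $\Gamma$ be the minimizing set, with ties broken by a fixed order. Put $\hat B=e^{-\beta}\sum_{i\in\Gamma}B_i$, which has the law of $B$. For $w\geq0$ on $[0,\infty)$, define
\[
 \mathcal Rw(y)=e^{-\beta}\,\E\sum_i\big[\one_{\{i\in\Gamma\}}w(\hat B)\big]_{B_i=y},
\]
where the bracket is evaluated after setting $B_i$ to $y$. Then $\E[B\,\mathcal Rw(B)]=\E[Bw(B)]$. If $w$ is non-increasing, both factors in the bracket are non-increasing in $y$, and so is $\mathcal Rw$.

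Write $\mathcal Rw(0)=\int w\,d\nu$, where $\nu$ is a finite measure. If $B_i=0$, $i\in\Gamma$ and $\hat B=0$, then all ancestors of $i$ are labelled $\wedge$. The mean number of such leaves is $e^{1/2-1}$, so $\nu(\{0\})\leq e^{-\beta-1/2}<1/2$. Choose $\delta>0$ with $\nu([0,\delta])\leq1/2$. For non-increasing $w$ with $\E[Bw(B)]=1$,
\[
 \mathcal Rw(0)\leq\frac{w(0)}2+\frac{\nu([0,\infty))}{\E[B;B\leq\delta]}.
\]
The iterates of the constant function $2$ are therefore uniformly bounded. By Helly's theorem, their Ces\`aro means have a limit point $w$. It is bounded and non-increasing, with $\E[Bw(B)]=1$ and $\mathcal Rw=w$ almost everywhere. The tree with one leaf gives $w(y)\geq e^{-\beta-3/2}w(e^{-\beta}y)$ almost everywhere, so $w>0$.

\smallskip\noindent
\emph{Step 2: the functional.}
Realize $A$ as $\psi(B)$ with $\psi$ non-decreasing and right-continuous, and set $\mathcal L(A)=\E[w(B)\psi(B)]$. This functional is $W_1$-Lipschitz. Since $w$ is non-increasing, this coupling minimizes $\E[w(B)A]$. With $A_i=\psi(B_i)$, we get
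\[
 \mathcal L(e^{-\beta}\Phi_1A)\leq e^{-\beta}\,\E\big[w(\hat B)f((A_i)_i)\big]
 \leq e^{-\beta}\,\E\Big[w(\hat B)\sum_{i\in\Gamma}A_i\Big]=\mathcal L(A).
\]
If equality holds, then $\Gamma$ is almost surely minimizing for $(A_i)_i$ as well. Consider the tree $(y_1+y_2)\wedge y_3$. For almost all triples, $y_1+y_2<y_3$ implies $\psi(y_1)+\psi(y_2)\leq\psi(y_3)$, and likewise with both inequalities reversed. Thus $\psi$ is additive almost everywhere. Being monotone and right-continuous, it is linear.

\smallskip\noindent
\emph{Step 3: conclusion.}
By Lemma~\ref{lem:stable}, the laws $e^{-\beta n}\Phi_nA$ stay at bounded $\dist$ from $B$. Their means are thus bounded away from $0$ and $\infty$, and by \eqref{eq:v} they are precompact in $W_1$. The values of $\mathcal L$ decrease to a limit $c$. Every limit point is a case of equality in Step~2, so it equals $cB$, and $c>0$. Continuity of the flow extends the convergence to real $\tau$.
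\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
Write $p(\tau)$ for the law of $K$. The functions
\[
 y\mapsto\E[(y+A)\wedge x]-\E[A\wedge x],\qquad y\mapsto\E[y\wedge A\wedge x]
\]
are concave, non-decreasing, vanish at $0$ and are at most $y\wedge x$. Hence, if $|M_A-M_{\tilde A}|\leq\eta M_{p(\tau)}$ everywhere, then $\mathcal V(A)-\mathcal V(\tilde A)$ integrates $y\wedge x$ to at most $\frac92\eta M_{p(\tau)}(x)$ in absolute value.

By \eqref{eq:perturbed}, $M_{p(\tau+h)}\leq e^2M_{p(\tau)}$ for $h\in[0,1]$, and the error $e$ contributes at most $M_{p(\tau+h)}/m(\tau)$. Gronwall's lemma and \eqref{eq:Mgrowth} give, for large $\tau$,
\[
 \dist\big(p(\tau+h),\Phi_hp(\tau)\big)\leq C/m(\tau),\qquad0\leq h\leq1.
\]
Summing over unit intervals with Lemma~\ref{lem:stable} and $m\asymp e^{\tau/2}$, we obtain the same bound for all $h\geq0$.

Now let $h\to\infty$, using Lemma~\ref{lem:convergence}, and then $\tau\to\infty$. This shows that $e^{-\beta\tau}K$ converges to a positive multiple of $B$, in law and in mean. Since $\E[K]\sim\xi/2$, we get $\xi\sim c_2d^\beta$, and $K/\xi$ converges in law to $B$. The sequence $p_k$ is non-increasing and $\varphi$ is continuous. Therefore $\varphi$ is non-increasing, and $\xi p_k\to\varphi(y)$ whenever $k/\xi\to y>0$. Finally, $\E[S\wedge n]=m\,\PP(K<n)$.
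\end{proof}

\section{The scaling limit}\label{sec:limit}

\subsection{Removing the small avalanches}
Fix $\lambda\geq1$ and $\varepsilon\in(0,1)$. The \emph{Poisson chain} acts on point configurations in $\T\times(0,\infty)$. At step $j$, let $\tilde\omega_j\in\T$ be the position of the lowest point. Draw an independent length $W$ with
\[
 \PP(W>y)=\varphi(y)/\varphi(\varepsilon),\qquad y\geq\varepsilon.
\]
Then replace the configuration above the arc $[\tilde\omega_j,\tilde\omega_j+W/\lambda]$ by a fresh Poisson process of constant intensity. The value of the intensity only rescales the heights. A step with $W\geq\lambda$ erases the past, so the chain has a unique stationary version.

On $\Z/N\Z$, take $t=t_{N/\lambda}$, so that $\xi=N/\lambda$, and observe the model at its $t$-cuts. Call the fitness minus $t$ the \emph{height}. By Lemma~\ref{lem:hierarchy}, a step of this \emph{coarse chain} selects the lowest site, draws an independent $t$-avalanche, and gives fresh $\operatorname{Exp}(1)$ heights to its range. Call the step \emph{large} if $X>\varepsilon\xi$, and \emph{small} otherwise. Steps are large independently, with probability
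\[
 p\sim\varphi(\varepsilon)\,m/\xi\qquad(N\to\infty).
\]
Let $\omega_j\in\T$ be the site selected at the $j$th large step, divided by $N$. Let $\PP^\circ$ be the Palm law of the stationary model seen from the beginning of a large step.

\begin{lemma}[Poisson approximation]\label{lem:poisson}
Fix $\lambda$ and $H>0$, and let $J=\lfloor H\varphi(\varepsilon)\rfloor$. Consider the law of $(\omega_j)_{j\leq J}$ under $\PP^\circ$, and that of $(\tilde\omega_j)_{j\leq J}$ for the stationary Poisson chain. Their Prokhorov distance, for the maximum metric on $\T^J$, tends to zero as $N\to\infty$ and then $\varepsilon\to0$.
\end{lemma}

\begin{proof}
In both chains, each large step refreshes the whole circle independently, with probability $\varphi(\lambda)/\varphi(\varepsilon)+o(1)$. Two copies can be made to agree after such a step. The initial state is thus forgotten after $\lceil H_0\varphi(\varepsilon)\rceil$ large steps, except with probability at most $e^{-H_0\varphi(\lambda)}+o(1)$. Since $H$ is arbitrary, it suffices to prove the statement when the coarse chain starts from independent $\operatorname{Exp}(1)$ heights and the Poisson chain from a Poisson process.

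\smallskip\noindent
\emph{Step 1: a bound on the selected heights.}
Attach to every fresh height an independent mark, namely the avalanche that it triggers if it is selected. Let $\gamma_v$ be the largest height selected since site $v$ was last refreshed, with $\gamma_v=0$ if there is none. These are the locking thresholds of \cite{MZ1}. Condition on the sites, heights and marks selected so far. By induction and lack of memory, the current heights are independent with laws $\gamma_v+\operatorname{Exp}(1)$, and their marks are still independent samples.

If $h_k$ is the height selected at step $k$, then $E_k=\sum_v(h_k-\gamma_v)_+$ is therefore $\operatorname{Exp}(1)$ given the past. The selection raises $\sum_v\gamma_v$ by $E_k$, to a value at least $Nh_k$. The refreshment can only lower this sum. Hence
\[
 Nh_k\leq E_1+\cdots+E_k.
\]
Fix $\eta>0$ and put $k_*=\lceil2H\xi/(\eta m)\rceil$. Apply Markov's inequality twice. For large $N$, with probability at least $1-2\eta$, the first $J$ large steps occur among the first $k_*$ steps, and all these $k_*$ steps have
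\[
 h_k\leq\frac hm,\qquad h:=\frac{3H}{\eta^2\lambda}.
\]
The constant $h$ does not depend on $\varepsilon$.

\smallskip\noindent
\emph{Step 2: small steps do not interfere.}
Call a site \emph{active} if its mark is large and its height is at most $h/m$. A refreshed site becomes active with probability at most $ph/m$. The site selected by a small step is not active. By the conditional law in Step~1, each other site in its range was active with conditional probability at most $ph/m$. The mean number of active sites created or destroyed by small steps, among the first $k_*$ steps, is thus at most
\[
 2k_*\,\E[S;X\leq\varepsilon\xi]\,\frac{ph}m
 \leq\frac{4Hh}\eta F(\varepsilon)\varphi(\varepsilon)+o(1).
\]
By monotonicity of $\varphi$ and Proposition~\ref{prop:profile},
\[
 F(\varepsilon)\varphi(\varepsilon)\leq F(\varepsilon)^2/\varepsilon\leq C\varepsilon^{2\sigma-1}\longrightarrow0.
\]

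\smallskip\noindent
\emph{Step 3: the active sites.}
Consider the \emph{reduced chain}, which records only active sites. At each step it selects the lowest one and refreshes the range given by its mark, and it stops if there is no active site. Give it the same initial state as the coarse chain, and the fresh values of the successive large steps. Outside the exceptional events of Steps~1 and~2, it makes $J$ steps and selects $\omega_1,\ldots,\omega_J$.

Divide positions by $N$ and multiply heights by $m$. By \eqref{eq:profile}, the active sites of a fresh configuration converge to a Poisson process of intensity $\lambda\varphi(\varepsilon)$ on $\T\times[0,h]$, and their values of $X/\xi$ converge to independent copies of $W$. In the limit there are no ties, and no other point lies above an endpoint of a refreshed arc. The first $J$ steps are therefore an almost surely continuous function of finitely many such configurations.

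So the reduced chain converges to the Poisson chain stopped when its lowest point exceeds $h$. The reduced chain stops within $J$ steps only on the exceptional events, and the same probability bound passes to the limit. The required distance is thus at most $C\eta$ in the double limit, and $\eta$ is arbitrary.
\end{proof}

\subsection{Restoring the time}
Put $Z^N_u=Y^N_{\lfloor u\Theta_N\rfloor}/N$. From the stationary Poisson chain, define
\[
 Z^{\lambda,\varepsilon}_u=\tilde\omega_{\lceil u\lambda^D\varphi(\varepsilon)\rceil}.
\]
A \emph{test functional} of a path $z$ is a bounded Lipschitz function of finitely many integrals $\int f(u,z_u)\,du$, where each $f$ is Lipschitz on $\R\times\T$ and supported in some $[0,U]\times\T$.

\begin{proposition}\label{prop:limit}
For every test functional $\Psi$,
\[
 \lim_{\lambda\to\infty}\limsup_{\varepsilon\to0}\limsup_{N\to\infty}
 \big|\E[\Psi(Z^N)]-\E[\Psi(Z^{\lambda,\varepsilon})]\big|=0.
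\]
\end{proposition}

\begin{proof}
Constants may depend on $\Psi$, but not on $\lambda$ or $\varepsilon$. We take $\lambda$ large, and then $N$ large. A \emph{cycle} consists of a large step and the small steps before the next large one. Under $\PP^\circ$, the numbers of updates $Q_1,Q_2,\ldots$ in the cycles are i.i.d., with mean $\overline Q=d^{(N)}/p$. Moreover, $Q_j$ is independent of $\omega_j$ and the earlier cycles taken together.

By \eqref{eq:circle} and \eqref{eq:marked}, $d^{(N)}/d=1+O(1/\lambda)$. Since $\Theta_N/\Theta(t)\to\lambda^D$,
\begin{equation}\label{eq:J}
 J_*:=\Theta_N/\overline Q=\lambda^D\varphi(\varepsilon)\,(1+O(1/\lambda)).
\end{equation}
A cycle contains a geometric number of avalanches. The last bound of Proposition~\ref{prop:time} thus gives $\E[Q_1^2]\leq Cd^{(N)}Nd/(mp)+C\overline Q^2$. As $Nd/m=\lambda\Theta(t)$ and $\varphi(\varepsilon)\geq\varphi(1)$,
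\begin{equation}\label{eq:var}
 v:=\frac{\E[Q_1^2]}{\overline Q\,\Theta_N}\leq C\lambda^{1-D}+\frac C{J_*}\leq C\lambda^{-\sigma}.
\end{equation}
Note also that $vJ_*\geq1$.

\smallskip\noindent
\emph{Step 1: passing to the Palm law.}
Let $\vartheta_n$ be the shift by $n$ updates. For every $k\geq1$, the inversion formula reads
\[
 \E[\Psi(Z^N)]=\frac1{k\overline Q}\,\E^\circ\sum_{n=0}^{Q_1+\cdots+Q_k-1}\Psi(Z^N)\circ\vartheta_n.
\]
A shift by $n$ changes $\Psi$ by at most $Cn/\Theta_N$. Take $k=\lceil\sqrt vJ_*\rceil$. Then $(Q_1+\cdots+Q_k)/(k\overline Q)$ has variance at most $\sqrt v$, and $k\overline Q/\Theta_N\leq2\sqrt v$. Hence $\E[\Psi(Z^N)]$ and $\E^\circ[\Psi(Z^N)]$ differ by at most $Cv^{1/4}$.

\smallskip\noindent
\emph{Step 2: one position per cycle.}
By Doob's inequality, the times $(Q_1+\cdots+Q_j)/\Theta_N$ differ from $j/J_*$ by $O(\sqrt v)$ in $L^2$, uniformly over $j\leq(U+1)J_*$. The mean fraction of a cycle spent in small avalanches is at most $C\varepsilon^a$, by \eqref{eq:Tlow}. The mean fraction spent in avalanches with more than $N/\sqrt\lambda$ sites is at most $C/\sqrt\lambda$, by \eqref{eq:circle} and \eqref{eq:marked}. During the rest of cycle $j$, the process $Z^N$ is within $1/\sqrt\lambda$ of $\omega_j$. Therefore
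\[
 \int f(u,Z^N_u)\,du=\sum_j\frac{Q_j}{\Theta_N}\,f\Big(\frac j{J_*},\omega_j\Big)+O\big(\sqrt v+\varepsilon^a+\lambda^{-1/2}\big)
\]
in $L^1(\PP^\circ)$. Replacing each $Q_j$ by $\overline Q$ changes the sum by a martingale with variance at most $Cv$. We are left with $J_*^{-1}\sum_jf(j/J_*,\omega_j)$, and conclude by \eqref{eq:J}, \eqref{eq:var} and Lemma~\ref{lem:poisson}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(i)} and {\rm(ii)}]
The asymptotics of $\Theta_x$ follow from Proposition~\ref{prop:profile}. By Proposition~\ref{prop:limit}, $\E[\Psi(Z^N)]$ is a Cauchy sequence for every test functional, and its limit does not depend on $r$.

Apply Proposition~\ref{prop:local} and \eqref{eq:marked} at level $t_{\delta N}$. For $|u-u'|\leq h$ and large $N$, the distance between $Z^N_u$ and $Z^N_{u'}$ exceeds $\sqrt\delta$ with probability at most $C(h\delta^{-D})^a+C\sqrt\delta$. A Lipschitz function of $Z^N_u$ is therefore close in $L^1$, uniformly in large $N$, to its average against a Lipschitz kernel concentrated near $u$. It follows that the finite-dimensional distributions converge at positive times, and then at all times by stationarity. The limit is stationary and stochastically continuous, which proves (i).

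For (ii), fix $u_1,\ldots,u_k$. The vectors $(Y_{\lfloor u_i\Theta_x\rfloor}/x)_i$ are tight by Theorem~\ref{thm:general}. Apply Proposition~\ref{prop:local} to both $Y$ and $Y^N$, with $N=\lfloor\lambda x\rfloor$ and $t=t_{\sqrt\lambda x}$. Since $\Theta_x/\Theta_N\to\lambda^{-D}$, every subsequential limit, divided by $\lambda$ and reduced modulo $1$, is within total variation distance $C\lambda^{-a}$ of
\[
 \big(Z^\circ_{u_i/\lambda^D}-Z^\circ_0\big)_{i\leq k}.
\]
Letting $\lambda\to\infty$ shows that all subsequential limits coincide, and that they do not depend on $r$. Replacing $x$ by $bx$ shows that $(Z_{b^Du}/b)_u$ has the law of $Z$. The increments are stationary because those of $Y$ are, and $Z_1\neq0$ by Theorem~\ref{thm:general}(ii).
\end{proof}

\subsection{The jump tail}
The remaining ingredient is that the last update of a large avalanche is asymptotically uniform in its range.

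\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(iii)} and {\rm(iv)}]
Part (iv) follows from Theorem~\ref{thm:general}(iii), since $x_n\asymp n^{1/D}$. For (iii), let $x>r$ be an integer. By \eqref{eq:jump},
\begin{equation}\label{eq:right}
 \PP(Y_1>x)=\int_0^\infty\frac{\E[(X-y^*-x)_+]}m\,e^{-\tau}\,d\tau.
\end{equation}
We claim that, if $x\to\infty$ and the level $s$ satisfies $x/\xi(s)\to z\in(0,\infty)$, then
\begin{equation}\label{eq:claim}
 \frac{\E[(X-y^*-x)_+]}m\longrightarrow\psi(z):=\frac12\int_z^\infty\Big(1-\frac{z^2}{y^2}\Big)\varphi(y)\,dy.
\end{equation}

Decompose according to the last graft, at level $s-v/x$. Let $X$ and $S$ refer to its host, let $y'^*$ be its last site, and put $X''=X\vee(u+X')$ and $S''=X''+1$. The left side of \eqref{eq:claim} equals
\[
 \int_0^{xs}\frac1{m(s)}\,\E\Big[\sum_{u=0}^Xe^{-vS''/x}\,\frac{(X''-u-y'^*-x)_+}x\Big]\,dv.
\]
Only $S''>x$ contributes. The integrand is thus at most $e^{-v}$ for $v\geq1$, and it is bounded for $v\leq1$ by \eqref{eq:Smom}.

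Fix $v>0$. Since $\sigma<1$, we have $m/x\to0$. The level $s-v/x$ therefore has asymptotically the same $\tau$, $m$ and $\xi$ as $s$. Replacing the graft by a single point changes the sum by at most $C_vSS'/x$, and the integrand by $O(m/x)$. The integrand is then
\[
 \frac1m\,\E\Big[e^{-vS/x}\,\frac{(S-x)_+^2}{2x}\Big]+o(1).
\]
For functions $g$ with $g(0)=0$, one has $\E[g(S)]/m=\E[g(K+1)-g(K)]$, and $K/\xi$ converges in law to $B$. So this expression converges. Integration in $v$ turns the function inside the expectation into $(S-x)_+^2/(2S)$, whose derivative in $S$ is $(1-x^2/S^2)_+/2$. This proves \eqref{eq:claim}.

Substitute $z=x/(c_2e^{\beta\tau})$ in \eqref{eq:right}. By \eqref{eq:Smom}, the ratio in \eqref{eq:claim} is at most $\min(1,Cz^{-3})$. Dominated convergence gives
\[
 x^{2\sigma}\,\PP(Y_1>x)\longrightarrow2\sigma c_2^{2\sigma}\int_0^\infty z^{2\sigma-1}\psi(z)\,dz\in(0,\infty).
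\]
For $\PP(Y_1<-x)$, replace $X-y^*$ by $y^*$. The argument and the limit are unchanged, because $\sum_u(u-x)_+=\sum_u(X-u-x)_+$.
\end{proof}

\end{document}
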